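\documentclass[10pt]{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage{setspace}

\allowdisplaybreaks

\title{A linear version of von Neumann's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cU}{{\mathcal U}}

\begin{document}

\onehalfspacing

\begin{abstract}
We show that every non-injective ${\rm II}_1$ factor with separable predual and a Cartan subalgebra contains the free group factor as a completely contractively complemented operator space. For an arbitrary non-amenable group, we show that the span of $n$ free generators factors through the group von Neumann algebra with constant $n^{o(1)}$. As an application, we obtain bounds on the spectral radius which are uniform over all non-amenable ergodic measure preserving equivalence relations.
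\end{abstract}

\maketitle

\section{The factorization constant}

For a countable group $\Gamma$, we write $\lambda$ for the left-regular representation, $C^*_{\rm red}(\Gamma) \subset L(\Gamma)$ for the $C^*$-algebra and the von Neumann algebra that it generates, and $\tau$ for the canonical trace. The spectral radius of a finite symmetric set $S \subset \Gamma$ is $\rho(S) := |S|^{-1}\|\sum_{s \in S}\lambda(s)\|$. Testing against $\delta_e$ shows that $\rho(S) \geq |S|^{-1/2}$.

Let $g_1,\dots,g_n$ be a basis of the free group $\F_n$ and let $E_n \subset L(\F_n)$ be the span of $\lambda(g_1),\dots,\lambda(g_n)$. We refer to \cite{pisier} for the language of operator spaces. By \cite[Proposition 1.1]{haapis}, all matrices $c_1,\dots,c_n$ satisfy
\begin{equation} \label{eqhp}
[c] \leq \Big\|\sum_i \lambda(g_i) \otimes c_i\Big\| \leq 2[c], \qquad [c] := \max\Big\{\Big\|\sum_i c_i^*c_i\Big\|, \Big\|\sum_i c_ic_i^*\Big\|\Big\}^{1/2}.
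\end{equation}
The factorization constant of $E_n$ through an operator space $M$ is
$$\gamma_M(E_n) := \inf \big\{ \|u\|_{\rm cb}\|v\|_{\rm cb} \ \big| \ u \colon E_n \to M,\ v \colon M \to E_n,\ vu = {\rm id} \big\}.$$
Haagerup-Pisier \cite{haapis} showed that $\gamma_M(E_n) \geq n^{1/2}/2$ for every injective von Neumann algebra $M$. At the other extreme, $\gamma_M(E_n) \leq 2$ if $M$ is a tracial von Neumann algebra that contains $L(\F_2)$.

Von Neumann's problem asks whether non-amenability is always caused by a free group. Pisier proposed to study it by means of the numbers $\gamma_M(E_n)$, see \cite[Section 3.3]{thom}. In its strongest form, the linear version of the problem asks whether these numbers are bounded for every non-injective $M$, and whether even the identity of $L(\F_2)$ factors through $M$. Thom \cite{thom} proved that every non-amenable group has finite symmetric subsets of polynomially small spectral radius. Together with an argument of Pisier, this gives $\gamma_{L(\Gamma)}(E_n) \leq n^{1/2-\delta}$ for infinitely many $n$ and some $\delta>0$ that depends on $\Gamma$. That argument bounds $\gamma_{L(\Gamma)}(E_n)$ by $2(n\rho(S))^{1/2}$ with $|S|=n$, so it cannot get below $n^{1/4}$.

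The multiplicative versions of the problem are better understood. Gaboriau-Lyons \cite{gl} found $L(\F_2)$ inside the crossed product of a Bernoulli action of any non-amenable group, and Berendschot-Vaes \cite{bv} constructed a measure equivalence embedding of $L(\F_2)$ into any non-injective ${\rm II}_1$ factor. On the other hand, Jiang-Wu \cite{jw} recently exhibited a non-injective group measure space factor that does not contain $L(\F_2)$.

In this note, we show that the linear version has a positive answer for all group measure space ${\rm II}_1$ factors, with optimal constants and with no need to enlarge or amplify the algebra. For group von Neumann algebras, we obtain a positive answer up to a factor $n^{o(1)}$.

\section{The main results}

Recall that a Cartan subalgebra of a ${\rm II}_1$ factor $M$ is a maximal abelian subalgebra whose normalizer generates $M$. The basic example is $L^\infty(X) \subset L^\infty(X) \rtimes \Gamma$ for a free ergodic probability measure preserving action. We denote by $B_\ell$ the ball of radius $\ell$ in $\F_2$.

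\begin{thm} \label{cartan}
Let $M$ be a non-injective ${\rm II}_1$ factor with separable predual which has a Cartan subalgebra.
\begin{enumerate}
\item[(i)] For all $\ell \in \N$ and $\varepsilon>0$, there is a homomorphism $\sigma \colon \F_2 \to \cU(M)$ such that
\begin{equation} \label{eqfree}
\Big\|\sum_{w \in B_\ell} \sigma(w) \otimes c_w\Big\| \leq (1+\varepsilon) \Big\|\sum_{w \in B_\ell} \lambda(w) \otimes c_w\Big\|
\end{equation}
for all $d \in \N$ and all $c_w \in M_d(\C)$.
\item[(ii)] There are a complete isometry $u \colon L(\F_2) \to M$ and a unital completely positive map $v \colon M \to L(\F_2)$ with $vu={\rm id}$. In particular, $\gamma_M(E_n) \leq 2$ for all $n$.
\end{enumerate}
\end{thm}

\begin{thm} \label{group}
Let $\Gamma$ be a countable non-amenable group and let $M$ be $L(\Gamma)$ or $C^*_{\rm red}(\Gamma)$. For every $\varepsilon>0$, we have $\gamma_M(E_n) \leq n^{\varepsilon}$ for all sufficiently large $n$.
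\end{thm}

The content of Theorem \ref{cartan}(i) lies in the uniformity in $d$. For a fixed $d$, large random unitary matrices already satisfy \eqref{eqfree}, see \cite{cm}.

Both proofs split an operator into two sparse halves and control the halves with a restricted isometry. Splittings of this kind belong to the theory of Littlewood functions \cite{lacunary, ggmt}. The idea of combining them with restricted isometries comes from OpenAI's solution of Dixmier's problem \cite{openai}, see also Alekseev's account \cite{alekseev}. There, the restricted isometry acts on an auxiliary matrix algebra. The main difficulty for us is that everything has to take place inside $M$.

We start with three lemmas. The first two are standard. Graphs are countable and may have loops and multiple edges, and $e(F)$ is the number of edges with both endpoints in the vertex set $F$.

\begin{lem} \label{hall}
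Let $c$ be a function from the vertices of a graph to the non-negative integers, such that $e(F) \leq \sum_{x \in F} c(x)$ for every finite set $F$. Then each edge can be assigned to one of its endpoints in such a way that each vertex $x$ receives at most $c(x)$ edges.
\end{lem}
\begin{proof}
Associate with each edge the finite set of pairs $(x,j)$, where $x$ is an endpoint and $1 \leq j \leq c(x)$. If $k$ edges have $F$ as their set of endpoints, then the union of their sets has $\sum_{x \in F}c(x) \geq e(F) \geq k$ elements. Hall's marriage theorem, which holds for infinite families of finite sets, provides distinct representatives.
\end{proof}

We set $\Sigma := \{g_1,g_1^{-1},g_2,g_2^{-1}\} \subset \F_2$ and $\omega(t) := 9\,(t \ln(4/t))^{1/2}$. The function $\omega$ is increasing on $(0,1]$ and tends to $0$ as $t \to 0$. We write $1_J$ for the projection onto the coordinates in a set $J$.

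\begin{lem} \label{rip}
For all $1 \leq k \leq N$, there are unitary matrices $W_a \in M_N(\C)$, $a \in \Sigma$, such that
$$\|1_I W_aW_b^* 1_J\| \leq \omega(k/N)$$
whenever $a \neq b$ and $|I|,|J| \leq k$.
\end{lem}
\begin{proof}
We may assume that $N \geq 2$. Choose the $W_a$ independently according to Haar measure. For $a \neq b$ and unit vectors $\xi,\eta$, the event $|\langle W_aW_b^*\xi,\eta\rangle|^2>t$ has probability $\max\{0,1-t\}^{N-1} \leq \exp(-tN/2)$.

For each $k$-element set $J$, fix a $\frac14$-net with at most $81^k$ points in the unit sphere of $\C^J$. Put $x := 4N/k \geq 4$. The number of ways to choose $a \neq b$ and two points of these nets is at most
$$12 \cdot \Big(81^k \binom Nk\Big)^2 \leq 12 \cdot (221N/k)^{2k} \leq (221x)^{2k} < x^{10k}.$$
Hence, for $t := 20 (k/N) \ln x$, there is a choice of the $W_a$ for which none of the corresponding events occurs. The norm of a matrix is at most twice its largest coefficient on a pair of $\frac14$-nets, and $2t^{1/2} \leq \omega(k/N)$.
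\end{proof}

The third lemma says that an approximate game of ping-pong is enough for \eqref{eqfree}. Its proof uses the usual averages along rays in a tree, as in \cite[Chapter 5]{bo}.

\begin{lem} \label{pingpong}
For all $\ell \in \N$ and $\varepsilon>0$, there is $\delta>0$ with the following property. Let $\sigma$ be a unitary representation of $\F_2$ on a Hilbert space $H$ and let $P_a \in B(H)$, $a \in \Sigma$, be projections such that
\begin{equation} \label{eqpp}
\sigma(a)(1-P_{a^{-1}})\sigma(a)^* = P_a \quad \text{and} \quad \|P_aP_b\| \leq \delta \quad \text{for } a \neq b.
\end{equation}
Then \eqref{eqfree} holds for all $d \in \N$ and all $c_w \in M_d(\C)$.
\end{lem}
\begin{proof}
Fix $r \in \N$. For an oriented edge $(g,ga)$ of the Cayley tree, set $P(g,ga) := \sigma(g)P_a\sigma(g)^*$. The first condition in \eqref{eqpp} says that $P(g,h)+P(h,g)=1$.

Assume first that $\delta=0$. If $g,h,k$ is a path with $k \neq g$, then $P(h,k) \leq 1-P(h,g) = P(g,h)$. Since any two edges lie on a common geodesic, the projections $P(g,h)$ generate a commutative $C^*$-algebra $C$. A character $\chi$ of $C$ selects for each edge the orientation on which it takes the value $1$, and then at most one edge leaves each vertex. Let $f_\chi(g)$ be the endpoint of the edge that leaves $g$, and let $f_\chi(g):=g$ if there is none. Consider the probability measures
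$$m_\chi^g := \frac1r \sum_{j=0}^{r-1} \delta_{f_\chi^j(g)}.$$
For adjacent $g$ and $h$, we have $f_\chi(g)=h$ or $f_\chi(h)=g$. Therefore $\|m_\chi^e - m_\chi^w\|_1 \leq 2|w|/r$ for all $w \in \F_2$.

Define $\xi_k \in C$ by $\chi(\xi_k) = m_\chi^e(k)^{1/2}$, so that $\xi_k=0$ for $k \notin B_r$. We have $\chi(\sigma(w)\xi_{w^{-1}k}\sigma(w)^*) = m_\chi^w(k)^{1/2}$, and $\sum_k (m_\chi^e(k)m_\chi^w(k))^{1/2}$ lies between $1-|w|/r$ and $1$. Thus
\begin{equation} \label{eqxi}
\Big\|\sum_k \xi_k^*\xi_k\Big\| \leq 1, \qquad \Big\|\sum_k \xi_k^*\sigma(w)\xi_{w^{-1}k} - \sigma(w)\Big\| \leq \frac{\ell}{r} \quad \text{for } w \in B_\ell.
\end{equation}

The measure $m_\chi^e$ depends only on the orientation of the edges in $B_r$. Hence $\xi_k$ is given by a polynomial in the projections $P(g,h)$ whose coefficients do not depend on $\sigma$ or the $P_a$. We fix such non-commutative polynomials and use them to define $\xi_k$ also for $\delta>0$. If $\delta$ is small enough in terms of $r$ and $\ell$, then \eqref{eqxi} holds with both bounds increased by $1/r$. Indeed, a sequence of counterexamples on spaces $H_j$ with $\delta_j \to 0$ would give a system with $\delta=0$ in $\prod_j B(H_j)/\bigoplus_j B(H_j)$ which violates \eqref{eqxi}.

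Now define $V \colon H \to \ell^2\F_2 \otimes H$ by $V\zeta := \sum_k \delta_k \otimes \xi_k\zeta$. We get $\|V\|^2 \leq 1+1/r$ and
$$\|V^*(\lambda(w) \otimes \sigma(w))V - \sigma(w)\| \leq (\ell+1)/r \quad \text{for } w \in B_\ell.$$
By Fell's absorption principle, $\lambda \otimes \sigma$ is a multiple of $\lambda$. Moreover, each $\|c_w\|$ is at most $\|\sum_g \lambda(g) \otimes c_g\|$. So \eqref{eqfree} holds as soon as $(1+(\ell+1)|B_\ell|)/r \leq \varepsilon$.
\end{proof}

From now on, $\cR$ is a countable Borel equivalence relation on a standard probability space $(X,\mu)$ which preserves $\mu$, and invariant null sets are discarded without mention. A partial automorphism is a Borel bijection between subsets of $X$ whose graph lies in $\cR$. Those from $X$ onto $X$ form the full group $[\cR]$. A subrelation is called finite if all its classes are finite, and $\cR$ is hyperfinite if it is an increasing union of finite subrelations. We use two standard facts from \cite{km}.
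\begin{enumerate}
\item[(a)] If $\cR$ is ergodic, then any two sets of equal measure are related by a partial automorphism.
\item[(b)] Every Borel family of non-empty finite subsets of $\cR$-classes has a Borel subfamily that is maximal among the subfamilies of pairwise disjoint sets \cite[Lemma 7.3]{km}.
\end{enumerate}

The next proposition is the heart of the proof of Theorem \ref{cartan}. The idea is to cut a graph into finite pieces at almost the least possible expense and then to contract the pieces. The contracted graph can have hardly any dense finite parts, since these would make a cheaper cut possible. At the same time, it has so few edges that they fit back into $X$. This is what passing to powers of a generating set cannot achieve.

\begin{prop} \label{extremal}
Let $\cR$ be ergodic and not hyperfinite, and let $\varepsilon>0$. There are a finite subrelation $\cF \subset \cR$ and an involution $\theta \in [\cR]$ without fixed points, such that almost every $\cR$-class $O$ has a subset $J$ with
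$$\theta(J) = O \setminus J \quad \text{and} \quad |J \cap C| \leq \varepsilon |C| \quad \text{for every $\cF$-class } C \subset O.$$
\end{prop}

The set $J$ is not required to depend measurably on $O$.

\begin{proof}
Choose $m \in \N$ such that $\delta := 1/(5m)$ satisfies $6\delta \leq \varepsilon$. Note that $\mu$ has no atoms.

\emph{Step 1: an almost optimal cut.} Let $\varphi_1,\varphi_2,\ldots \in [\cR]$ be elements whose graphs cover $\cR$. For $d \in \N$, we regard $(j,x) \in \{1,\dots,d\} \times X$ as an edge between $x$ and $\varphi_j(x)$. Let $\nu$ be the product of the counting measure and $\mu$. A finite subrelation $\cS$ cuts an edge if its endpoints lie in different $\cS$-classes. For a Borel set $E$ of edges, put
$$\beta(E) := \inf_{\cS} \nu(\{e \in E \mid \cS \text{ cuts } e\}),$$
where $\cS$ runs through the finite subrelations of $\cR$.

For some $d$, the set of all edges has $\beta>0$. Otherwise, for each $d$ there is $\cS_d$ which cuts a set of measure at most $2^{-d}$. Then $\cR = \bigcup_k \bigcap_{d \geq k}\cS_d$ by the Borel-Cantelli lemma, and $\cR$ is hyperfinite. Since $|\beta(E)-\beta(E')| \leq \nu(E \triangle E')$ and $\nu$ has no atoms, we can choose $E$ with $0 < \beta := \beta(E) \leq \delta$. Put $\eta := \delta^2\beta/3$ and fix $\cS$ such that the set $E' \subset E$ of edges cut by $\cS$ satisfies
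$$\beta \leq \nu(E') \leq \beta+\eta.$$

\emph{Step 2: the contracted graph.} Let $G$ be the locally finite graph whose vertices are the $\cS$-classes and whose edge set is $E'$. All degrees below refer to $G$. Call a finite set $F$ of vertices dense if it spans a connected subgraph and
$$e(F) > \sum_{y \in F} \lfloor \delta \deg(y) \rfloor.$$
A dense set satisfies $|F| \leq e(F)+1 \leq 2e(F)$, and hence
\begin{equation} \label{eqdense}
\delta \sum_{y \in F} \deg(y) \leq e(F)+|F| \leq 3e(F).
\end{equation}
By (b), there is a maximal family $\cD$ of pairwise disjoint dense sets. Merging the $\cS$-classes in each member of $\cD$ yields a finite subrelation $\cS'$. It still cuts a subset of $E$ of measure at least $\beta$. Therefore, the edges of $G$ that lie inside members of $\cD$ have measure at most $\eta$.

Let $E'' \subset E'$ be the set of edges with no endpoint in a member of $\cD$. We integrate \eqref{eqdense} over a Borel set that contains one point from each of the merged classes. Since $\mu$ is invariant, this gives
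\begin{equation} \label{eqloss}
\nu(E' \setminus E'') \leq 3\eta/\delta = \delta\beta \leq \delta\, \nu(E').
\end{equation}
By maximality, no dense set is disjoint from $\bigcup \cD$. Summing over connected components, we see that $e(F) \leq \sum_{y \in F}\lfloor \delta\deg(y)\rfloor$ for every finite set $F$ of vertices outside $\bigcup \cD$. So Lemma \ref{hall} applies within each $\cR$-class. It assigns each edge in $E''$ to one of its endpoints in such a way that $y$ receives at most $\delta \deg(y)$ edges.

\emph{Step 3: moving the half-edges into $X$.} Let $H := E' \times \{0,1\}$ be the space of half-edges of $G$. Its measure is $2\nu(E') \in (0,4\delta]$. Each half-edge has an endpoint in $X$, and $H$ is a disjoint union of $2d$ pieces on each of which the endpoint map is injective and measure preserving. Take as many copies of $H$ as possible with total measure at most $1$. By (a), we can embed them disjointly into $X$, preserving the measure, so that each half-edge lands in the $\cR$-class of its endpoint. The points that are left over have measure less than $4\delta$.

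Define a finite subrelation $\cF_0$ as follows. In each copy of $H$, the half-edges at a given vertex of $G$ form one class, and each left-over point is a class by itself. Let $Z \subset X$ consist of the left-over points and all copies of halves of edges in $E' \setminus E''$. By \eqref{eqloss}, we have $\mu(Z) < 5\delta = 1/m$.

On $X \setminus Z$, let $\theta$ exchange the two halves of each copy of an edge in $E''$. Split $Z$ into sets $Z_0,Z_1$ of equal measure and use (a) to let $\theta$ exchange $Z_0$ and $Z_1$. For an $\cR$-class $O$, let $J_0 \subset O \setminus Z$ contain, from each copy of an edge in $E''$, the half at the endpoint to which the edge was assigned in Step 2. Then $J := J_0 \cup (Z_0 \cap O)$ satisfies $\theta(J) = O \setminus J$. Moreover, $|J_0 \cap C| \leq \delta|C|$ for every $\cF_0$-class $C \subset O$.

\emph{Step 4: diluting $Z$.} It suffices to find a finite subrelation $\cF \supset \cF_0$ such that
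$$h(C) := |C| - m|C \cap Z| \geq 0$$
for almost every $\cF$-class $C$. Indeed, we then have $|J \cap C| \leq \delta|C|+|C|/m = 6\delta|C|$.

Use (b) to choose a maximal disjoint family of non-empty finite $\cF_0$-invariant subsets $C$ of $\cR$-classes with $h(C)=0$. Let $Y$ be the complement of their union. We take these sets, together with the $\cF_0$-classes in $Y$, as the classes of $\cF$. By invariance of the measure,
$$\mu(Y) - m\mu(Y \cap Z) = 1-m\mu(Z)>0.$$
So there is $i>0$ such that the $\cF_0$-classes in $Y$ with $h=i$ fill a set of positive measure. Suppose that the same were true for $h=-j$ with some $j>0$. By ergodicity, almost every $\cR$-class would contain infinitely many classes of both kinds. But a union of $j$ classes of the first kind and $i$ classes of the second kind has $h=0$, contrary to maximality. Hence $h \geq 0$ on almost all classes in $Y$.
\end{proof}

The classes of $\cF$ provide matrix algebras inside $M$ to which Lemma \ref{rip} can be applied. The unitaries that we build from them are modelled on the zig-zag product of Reingold-Vadhan-Wigderson \cite{rvw}.

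\begin{proof}[Proof of Theorem \ref{cartan}:]
(i) By Feldman-Moore \cite{fm}, $M$ is the von Neumann algebra of an ergodic relation $\cR$ as above, twisted by a circle-valued $2$-cocycle. We need the following description. The algebra $M$ acts faithfully by decomposable operators on $\int^{\oplus}_X \ell^2([x]_{\cR})\, d\mu(x)$. Every partial automorphism $\varphi$ gives a partial isometry $u_\varphi \in M$. In each fibre, $u_\varphi$ sends $\delta_y$ to a unimodular multiple of $\delta_{\varphi(y)}$ if $y$ is in the domain of $\varphi$, and to $0$ otherwise. Finite subrelations give subalgebras of type I. Since $M$ is not injective, it follows that $\cR$ is not hyperfinite.

Let $\delta$ be given by Lemma \ref{pingpong}, choose $t \in (0,1)$ with $\omega(t) \leq \delta$, and apply Proposition \ref{extremal} with $t$ in place of $\varepsilon$. Let $\varphi$ be the restriction of $\theta$ to a Borel set which meets each $\theta$-orbit once. Then $T := u_\varphi+u_\varphi^*$ is a self-adjoint unitary, and on almost every fibre $\ell^2(O)$ we have
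\begin{equation} \label{eqT}
T(1-1_J)T = 1_J.
\end{equation}

Let $X_N$ be the union of the $\cF$-classes of size $N$, and enumerate these classes by means of a Borel linear order on $X$. Let $\psi_i$ map the first point of each such class to its $i$-th point. The elements $u_{\psi_i}u_{\psi_j}^*$ are matrix units, so they define a unital embedding $M_N(\C) \to 1_{X_N}M1_{X_N}$. For an $\cF$-class $C$ of size $N$, the resulting action of $M_N(\C)$ on $\ell^2(C)$ is the standard one, up to conjugation by a diagonal unitary. For each $N$, take the matrices from Lemma \ref{rip} with $k = \lfloor tN \rfloor$, or identity matrices if $k=0$. Summing over $N$, we obtain unitaries $W_a \in M$ for $a \in \Sigma$. They preserve each $\ell^2(C)$, and $|J \cap C| \leq \lfloor t|C|\rfloor$. Hence, on almost every fibre,
\begin{equation} \label{eqW}
\|1_J W_aW_b^* 1_J\| \leq \omega(t) \leq \delta \quad \text{for } a \neq b.
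\end{equation}

Now put
$$\sigma(a) := W_a^*\,T\,W_{a^{-1}}, \qquad a \in \Sigma.$$
Since $\sigma(a^{-1}) = \sigma(a)^*$, this defines a homomorphism $\sigma \colon \F_2 \to \cU(M)$. By \eqref{eqT} and \eqref{eqW}, the projections $P_a := W_a^*1_JW_a$ on $\ell^2(O)$ satisfy \eqref{eqpp}. So Lemma \ref{pingpong} gives \eqref{eqfree} on almost every fibre, and therefore in $M$.

(ii) We first observe that in (i) we can also make $|\tau(\sigma(w))|$ as small as we like for finitely many given $w \neq e$, where $\tau$ is the trace of $M$. Indeed, by Powers \cite{powers}, for every $\eta>0$ some average of conjugates $\lambda(gwg^{-1})$ has norm at most $\eta$. If $B_\ell$ contains these conjugates and $\varepsilon \leq 1$, then \eqref{eqfree} gives $|\tau(\sigma(w))| \leq 2\eta$.

For $x \in L(\F_2)$, write $\hat x(w) := \tau(\lambda(w)^*x)$. By De Canni\`ere-Haagerup \cite{dch}, there are finitely supported functions $\phi_k$ on $\F_2$ which converge pointwise to $1$, such that the maps $x \mapsto \sum_w \phi_k(w)\hat x(w)\lambda(w)$ are complete contractions on $L(\F_2)$. Choose $\ell_k \geq k$ such that $\phi_k$ is supported in $B_{\ell_k}$.

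Let $p_1,p_2,\ldots$ be non-zero projections in the Cartan subalgebra with sum $1$. Each $M_k := p_kMp_k$ satisfies the hypotheses of the theorem. Let $\tau_k$ be its normalized trace. Choose $\sigma_k \colon \F_2 \to \cU(M_k)$ which satisfies \eqref{eqfree} with $\ell = \ell_k$ and $\varepsilon = 1/k$, and such that
\begin{equation} \label{eqtrace}
|\tau_k(\sigma_k(w))| \leq \frac1{k|B_{\ell_k}|} \quad \text{for } 0<|w| \leq 2\ell_k.
\end{equation}
Then
$$u(x) := \bigoplus_k \frac{k}{k+1} \sum_w \phi_k(w)\hat x(w)\sigma_k(w)$$
defines a complete contraction $u \colon L(\F_2) \to \prod_k M_k \subset M$.

Let $Q$ be the tracial ultraproduct of the $(M_k,\tau_k)$ along a free ultrafilter. By \eqref{eqtrace}, the map $\lambda(w) \mapsto (\sigma_k(w))_k$ extends to a trace preserving embedding $L(\F_2) \subset Q$. Let $v$ be the map $M \to Q$, $y \mapsto (p_kyp_k)_k$, followed by the trace preserving conditional expectation onto $L(\F_2)$. It is unital and completely positive. The Fourier coefficient of $vu(x)$ at $g$ is the limit along the ultrafilter of
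$$\frac{k}{k+1}\sum_w \phi_k(w)\hat x(w)\,\tau_k(\sigma_k(g^{-1}w)).$$
For $k \geq |g|$, the terms with $w \neq g$ contribute at most $\|x\|/k$ by \eqref{eqtrace}. So the limit is $\hat x(g)$. Thus $vu={\rm id}$, which also forces $u$ to be completely isometric. The last assertion follows because $\gamma_{L(\F_2)}(E_n) \leq 2$.
\end{proof}

We turn to group algebras, where Proposition \ref{extremal} is not available. Here we use scalar linear combinations of many more than $n$ group elements. This replaces the quantity $(|S|\rho(S))^{1/2}$ in Pisier's argument by $|S|^{1/2}\rho(S)$, which measures the distance from the Ramanujan bound.

\begin{prop} \label{bound}
Let $S \subset \Gamma$ be a finite symmetric set and $n \leq |S|$. If $M$ is $L(\Gamma)$ or $C^*_{\rm red}(\Gamma)$, then
$$\gamma_M(E_n) \leq 36\, (\ln (4|S|))^{1/2} \Big( (2n\rho(S))^{1/2} + |S|^{1/2}\rho(S) \Big).$$
\end{prop}
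\begin{proof}
Put $N := |S|$ and $R := N\rho(S) \geq 1$. Consider the graph on $\Gamma$ with an edge from $x$ to $sx$ for each $(s,x) \in S \times \Gamma$. Testing $\sum_s\lambda(s)$ against the characteristic function of a finite set $F$ gives $e(F) \leq R|F|$. Apply Lemma \ref{hall} with $c = \lceil R \rceil \leq 2R$, and let $D_s$ be the set of those $x$ to which the edge $(s,x)$ is assigned. With $a_s := \lambda(s)1_{D_s}$ and $b_s := \lambda(s)-a_s$, we get
\begin{equation} \label{eqlit}
\sum_s a_s^*a_s \leq 2R, \qquad \sum_s b_sb_s^* \leq 2R.
\end{equation}

Apply Lemma \ref{rip} with $k=n$, and let $U=(U_{is})$ consist of $n$ rows of one of the matrices $W_aW_b^*$ with $a \neq b$. Its rows are orthonormal, and $\|U1_J\| \leq \omega(n/N)$ for $|J| \leq n$. We claim that
\begin{equation} \label{eqblock}
\|Uz\|_2 \leq \omega(n/N)\big(\|z\|_2 + n^{-1/2}\|z\|_1\big) \quad \text{for all } z \in \C^S.
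\end{equation}
To see this, we follow \cite{crt}: order the coordinates of $z$ by decreasing modulus and split $z$ into consecutive blocks $z_1,z_2,\ldots$ of length $n$, the last one possibly shorter. Then $\|z_{j+1}\|_2 \leq n^{-1/2}\|z_j\|_1$, and \eqref{eqblock} follows from the triangle inequality.

Set $x_i := \sum_s U_{is}\lambda(s)$. Then $x_i = A_i+A'_i$ with $A_i := \sum_s U_{is}a_s$ and $A'_i := \sum_s U_{is}b_s$. For a unit vector $\xi \in \ell^2\Gamma$ and $y \in \Gamma$, let $z^y \in \C^S$ have the coordinates $(a_s\xi)(y)$. We have $\sum_y \|z^y\|_2^2 \leq 2R$ by \eqref{eqlit}. Since $|a_s\xi| \leq \lambda(s)|\xi|$ pointwise, we also have
$$\sum_y \|z^y\|_1^2 \leq \Big\|\sum_s \lambda(s)|\xi|\Big\|^2 \leq R^2.$$
Therefore \eqref{eqblock} yields
$$\Big(\sum_i\|A_i\xi\|^2\Big)^{1/2} = \Big(\sum_y \|Uz^y\|_2^2\Big)^{1/2} \leq \omega(n/N)\big((2R)^{1/2} + n^{-1/2}R\big) =: \alpha.$$
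That is, $\sum_i A_i^*A_i \leq \alpha^2$. The same argument with $b_s^*$ and $\overline{U}$ gives $\sum_i A'_i(A'_i)^* \leq \alpha^2$. Writing each sum as a row times a column, we obtain
$$\Big\|\sum_i x_i \otimes c_i\Big\| \leq \alpha\Big\|\sum_i c_ic_i^*\Big\|^{1/2} + \alpha\Big\|\sum_i c_i^*c_i\Big\|^{1/2}.$$
By \eqref{eqhp}, the map $u \colon \lambda(g_i) \mapsto x_i$ satisfies $\|u\|_{\rm cb} \leq 2\alpha$.

The families $(x_i)$ and $(x_i^*)$ are orthonormal with respect to $\tau$. So $v(y) := \sum_i \tau(x_i^*y)\lambda(g_i)$ satisfies $vu={\rm id}$. For $y \in M \otimes M_d(\C)$ and $c_i := (\tau \otimes {\rm id})((x_i^* \otimes 1)y)$, Bessel's inequality gives
$$\sum_i c_i^*c_i \leq (\tau \otimes {\rm id})(y^*y), \qquad \sum_i c_ic_i^* \leq (\tau \otimes {\rm id})(yy^*).$$
Hence $\|v\|_{\rm cb} \leq 2$ by \eqref{eqhp}, and $\gamma_M(E_n) \leq 4\alpha$. It remains to insert $\omega(n/N) \leq 9(n\ln(4N)/N)^{1/2}$.
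\end{proof}

Sets that come close to the Ramanujan bound are supplied by the operator amplification theorem of Jeronimo-Mittal-Roy-Wigderson \cite{jmrw}, which extends a construction of Ta-Shma \cite{tashma}. It states the following.

\emph{Let $I$ be a finite set, $\rho_0 \in (0,1)$ and $\beta>0$. There is a constant $K$ such that for every $t \in (0,1)$ there is a non-empty multi-set $\mathcal W$ of at most $Kt^{-2-\beta}$ words in the alphabet $I$ with this property: if $(f_i)_{i \in I}$ are contractive matrices of any size whose average has norm at most $\rho_0$, then the average of the products $f_{i_1}\cdots f_{i_k}$ over all $i_1\cdots i_k \in \mathcal W$ has norm at most $t$.}

The same then holds for contractions on a separable Hilbert space, since we can compress to finite-dimensional subspaces and pass to the strong limit.

\begin{proof}[Proof of Theorem \ref{group}:]
By Kesten's theorem \cite{kesten}, some finite symmetric set $I \subset \Gamma$ has $\rho(I)<1$. Let $n \geq 2$. Apply the amplification theorem with $\beta=\varepsilon$ and $t=1/n$, and average the result with its adjoint. We obtain a symmetric probability measure $p$ on $\Gamma$ with $\|\lambda(p)\| \leq 1/n$, whose support has size $D \leq 2Kn^{2+\varepsilon}$. Note that $D \geq \|\lambda(p)\|^{-2} \geq 4$.

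By \cite[Corollary 4]{thom}, $p$ dominates a multiple of the characteristic function of a symmetric set $S$, and this multiple has total mass at least $1/(4\ln D)$. The operator norm is monotone on non-negative functions, so
$$|S| \leq 2Kn^{2+\varepsilon}, \qquad \rho(S) \leq \frac{4\ln D}{n} = O\Big(\frac{\ln n}{n}\Big).$$
For large $n$ we have $|S| \geq \rho(S)^{-2} \geq n$, and Proposition \ref{bound} gives $\gamma_M(E_n) = O(n^{\varepsilon/2}(\ln n)^{3/2})$.
\end{proof}

\begin{rem}
We do not know whether $\gamma_{L(\Gamma)}(E_n)$ is bounded for every non-amenable group. Our arguments also leave open the case of a general non-injective von Neumann algebra. Both proofs rely on sets of coordinates, such as $J$ and $D_s$, for which we have no substitute in that generality.
\end{rem}

\section{Some applications}

\subsection{Characterizations of amenability}

Combining our results with the lower bound of Haagerup-Pisier, we find that no intermediate power of $n$ can occur.

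\begin{cor}
Let $\Gamma$ be a countably infinite group with a free ergodic probability measure preserving action on a standard space $X$, and let $M := L^\infty(X) \rtimes \Gamma$. The following are equivalent.
\begin{enumerate}
\item The group $\Gamma$ is amenable.
\item There is $\varepsilon>0$ such that $\gamma_{L(\Gamma)}(E_n) \geq n^{\varepsilon}$ for infinitely many $n$.
\item There is $n$ such that $\gamma_M(E_n)>2$.
\end{enumerate}
\end{cor}
\begin{proof}
Each of the algebras $L(\Gamma)$ and $M$ is injective exactly when $\Gamma$ is amenable. So (1) implies (2) and (3) by \cite{haapis}. The converse implications follow from Theorem \ref{group} and Theorem \ref{cartan}.
\end{proof}

\subsection{A uniform bound on the spectral radius}

In the main result of \cite{thom}, the size of a set $S$ with $\rho(S)<\varepsilon$ has to depend on the group. Indeed, for every $d$ there are Golod-Shafarevich groups all of whose $d$-generated subgroups are finite, and these groups are non-amenable by Ershov \cite{ershov}. For equivalence relations, the dependence disappears.

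\begin{cor}
For every $\varepsilon>0$, there is $d \in \N$ with the following property. If $\cR$ is ergodic and not hyperfinite, then $[\cR]$ contains a symmetric multi-set of $d$ elements whose Markov operator on $\ell^2(O)$ has norm at most $\varepsilon$ for almost every class $O$.
\end{cor}
\begin{proof}
Apply Proposition \ref{extremal} with $\varepsilon^2/16$. On $\ell^2(O)$, let $T$ be the permutation operator of $\theta$ and let $P$ be the projection onto the functions that are constant on $\cF$-classes. We have $\|1_JP\| \leq \varepsilon/4$ and $T = 1_JT+T1_J$. Hence $\|PTP\| \leq \varepsilon/2$.

There are expanders of bounded degree on any number of vertices, see \cite{hlw}. Taking powers, we find $d_0$, depending only on $\varepsilon$, such that every finite set carries a symmetric multi-set of $d_0$ permutations whose Markov operator is within $\varepsilon/4$ of the projection onto the constants. Using these on the $\cF$-classes gives $\psi_1,\dots,\psi_{d_0} \in [\cR]$ with a Markov operator $m$ such that $\|m-P\| \leq \varepsilon/4$. The $d_0^2$ elements $\psi_i\theta\psi_j$ have the Markov operator $mTm$, and $\|mTm\| \leq \|PTP\|+\varepsilon/2 \leq \varepsilon$.
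\end{proof}

\subsection{Factors without free group subfactors}

Theorem \ref{cartan}(ii) passes to every tracial von Neumann algebra that contains $M$, by composing $v$ with a conditional expectation. Let $F$ be Thompson's group. Jiang-Wu \cite{jw} show that no corner of $L(F)$ contains $L(\F_2)$. They also show that $L(F)$ contains the crossed product $M$ of a free ergodic probability measure preserving action of $F$. This factor is non-injective because $F$ is non-amenable, see \cite[Theorems A and C]{jw} and the references given there.

\begin{cor}
The factors $M$ and $L(F)$ contain $L(\F_2)$ as a completely contractively complemented operator space, although neither contains it as a von Neumann subalgebra. The map $v$ in Theorem \ref{cartan}{\rm (ii)} cannot be chosen normal in general.
\end{cor}
\begin{proof}
Only the last assertion needs an argument. The contractions $u(\lambda(w))$ are mapped to unitaries by $v$, so they lie in its multiplicative domain $D$. If $v$ were normal, then $D$ would be a von Neumann algebra and $v|_D$ a normal $*$-homomorphism onto $L(\F_2)$. So $L(\F_2)$ would be a direct summand of $D$ and would embed into a corner of $M \subset L(F)$.
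\end{proof}

\end{document}
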